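# The conjectures of Kuznetsov–Smirnov and Fonarev for classical Hermitian symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kuznetsov–Smirnov conjecture, a refinement of Dubrovin's conjecture, for all Grassmannians, Lagrangian Grassmannians and spinor varieties. We also prove Fonarev's 2011 conjectures that his Lefschetz collection on $\mathrm{Gr}(k,n)$ is full and minimal, and the conjecture of Kuznetsov and Smirnov on its residual category.

## 1. Introduction

We work over $\mathbb C$. Let $X$ be a Fano variety of Picard rank one with $\omega_X=\mathcal O(-m)$, and put $D=D^b(X)$. Suppose $\mathcal B\subset D$ is admissible and $\mathcal B,\mathcal B(1),\dots,\mathcal B(m-1)$ are semiorthogonal. The *residual category* is
$$\mathcal R=\langle\mathcal B,\dots,\mathcal B(m-1)\rangle^\perp .$$
The functor $\tau(F)=\mathbb L_{\mathcal B}(F(1))$, where $\mathbb L$ denotes left mutation, is an autoequivalence of $\mathcal R$. Its power $\tau^{-m}$ is a shift of the Serre functor of $\mathcal R$ [KS1, Theorem 2.8].

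Assume that the small quantum cohomology of $X$, with quantum parameter $1$, is semisimple. Its spectrum $\mathrm{QS}$ is then a finite set with an action of $\mu_m=\langle g\rangle$. Let $\mathrm{QS}^\circ$ be the subset on which $c_1(X)$ vanishes. In this situation [KS2, Conjecture 1.3] reads as follows.

**Conjecture (Kuznetsov–Smirnov).** One can choose $\mathcal B$ so that:

1. $\mathcal B$ is generated by an $\mathrm{Aut}(X)$-invariant exceptional collection of length $|\mathrm{QS}\setminus\mathrm{QS}^\circ|/m$;
2. $\mathcal R$ is generated by completely orthogonal exceptional objects $T_\xi$, $\xi\in\mathrm{QS}^\circ$, which are permuted by $\mathrm{Aut}(X)$;
3. $\tau(T_\xi)$ is a shift of $T_{g\xi}$.

For $\mathrm{Gr}(k,n)$ there is also an explicit Lefschetz collection, due to Fonarev [F1]. The group $\mathbb Z/n$ acts on Young diagrams in the $k\times(n-k)$ box by cyclically rotating the boundary path. Call $\lambda$ *upper triangular* if $\lambda_i\le(n-k)(k-i)/k$ for all $i$. Call it *minimal* if it is the lexicographically least upper triangular diagram in its orbit. Let $o(\lambda)$ be the length of the orbit and $U$ the tautological subbundle, and put
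$$\mathcal A_i=\langle\Sigma^\lambda U^\vee:\lambda\text{ minimal},\ o(\lambda)>i\rangle .$$
Fonarev proved that $\mathcal A_0,\mathcal A_1(1),\dots,\mathcal A_{n-1}(n-1)$ are semiorthogonal. He conjectured that they generate $D$, and that no Lefschetz decomposition has first block properly contained in $\mathcal A_0$ [F1, Conjectures 4.4 and 4.6]. Kuznetsov and Smirnov conjectured that the residual category of $\mathcal A_{n-1}$ is generated by completely orthogonal exceptional objects [KS1, §3].

### Previous results

Fullness of Fonarev's collection was known for $k=2$ [K], for $\gcd(k,n)=1$ [F1], where it is also minimal, and for $k=3$ [KS1]. Complete orthogonality was known for $k=2$ [CMKMPS], for $k=3$, and for prime $k$ assuming fullness [KS1].

For Lagrangian Grassmannians and spinor varieties, suitable Lefschetz collections had been constructed only in low rank, up to $\mathrm{LGr}(5,10)$ [PS] and $\mathrm{OGr}_+(6,12)$ [BFS]. Full exceptional collections exist in all ranks [KP, F2, SvdK], but those results do not give the predicted Lefschetz structure.

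### New results

**Theorem A.** *The Kuznetsov–Smirnov conjecture holds for every $\mathrm{Gr}(k,n)$, for $\mathrm{LGr}(n,2n)$ with $n\ge2$, and for $\mathrm{OGr}_+(n,2n)$ with $n\ge5$.*

The smaller spinor varieties are projective spaces or a quadric. Quadrics are treated in [KS1] and the Cayley plane in [BKS]. Among irreducible compact Hermitian symmetric spaces this leaves only $E_7/P_7$, which we do not treat.

**Theorem B.** *For all $0<k<n$:*

1. *$D^b(\mathrm{Gr}(k,n))=\langle\mathcal A_0,\mathcal A_1(1),\dots,\mathcal A_{n-1}(n-1)\rangle$.*
2. *The residual category of $\mathcal A_{n-1}$ is generated by completely orthogonal exceptional objects, one for each diagram with $o(\lambda)<n$.*
3. *This Lefschetz decomposition is minimal.*

The two theorems concern different collections. On $\mathrm{Gr}(5,12)$, for example, Fonarev's residual category is zero, while $|\mathrm{QS}^\circ|=12$.

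### Method

Hsu [H] writes Kapranov's bundles as ordered monomials in the Hecke functors $\mathsf F_s$ of the shifted $q=0$ affine algebra. He derives semiorthogonality from a vanishing range for a single pair of operators. We view our bundles on Grassmannians as such monomials, with arbitrary degrees and in arbitrary order. A monomial becomes a configuration of fermions on $\mathbb Z$, and Bott's theorem, localization and a similar vanishing range on projective space bound all Homs between configurations (Lemma 3.1). We then move the interval of allowed degrees. Moving it for all configurations at once gives Theorem A, and moving it for one configuration at a time gives Theorem B.

The orderings in §2 imitate the Stokes filtration of the quantum connection, as in [GGI]. Cutting out exceptional objects with two opposite filtrations is an idea used in [SvdK].

### Conventions

Angle brackets denote the thick subcategory generated. In a semiorthogonal decomposition there are no Homs from right to left. We write $E\equiv F \bmod\mathcal N$ if $E$ and $F$ are isomorphic up to shift in $D/\mathcal N$. The transpose of a diagram $\lambda$ is $\lambda^T$.

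For an exact sequence of bundles $0\to A\to V\otimes\mathcal O\to B\to0$, the Schur complex resolves $\Sigma^\lambda A$ by the bundles $\Sigma^{\lambda/\alpha}V\otimes\Sigma^{\alpha^T}B$ with $\alpha\subset\lambda$. By induction on $\lambda$,
$$\Sigma^\lambda A\equiv\Sigma^{\lambda^T}B\quad\bmod\ \langle\Sigma^\alpha A:\alpha\subsetneq\lambda\rangle=\langle\Sigma^{\alpha^T}B:\alpha\subsetneq\lambda\rangle. \tag{S}$$
This remains true after tensoring everything with a vector bundle.

## 2. Rotating systems

Let $X$ be smooth and projective, with $\mathcal O(1)$ ample and $\omega_X=\mathcal O(-m)$, $m\ge2$. Let $\Xi$ be a finite set with a permutation $g$ and a map $u:\Xi\to\mathbb C$ such that $u(g\xi)=e^{2\pi i/m}u(\xi)$. Define the *height*
$$h_\theta(\xi)=\mathrm{Re}\,(e^{-i\theta}u(\xi)).$$
Divide $\mathbb R$ into closed intervals, called *chambers*, by a locally finite set invariant under translation by $2\pi/m$. Call $\theta$ *generic* if $\theta$ and $\theta+\pi$ are interior to chambers and $z\mapsto\mathrm{Re}(e^{-i\theta}z)$ is injective on $u(\Xi)\cup\{0\}$.

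A *rotating system* is a family of objects $E^K_\xi\in D$, indexed by chambers $K$ and by $\xi\in\Xi$, with the following properties.

* **(R1)** $E^{K+2\pi/m}_{g\xi}=E^K_\xi(1)$, and some $E^K_\xi$ is a line bundle.
* **(R2)** If $K$ and $K'$ share an endpoint $\theta$, then $E^K_\xi\equiv E^{K'}_\xi$ modulo $\langle E^K_\eta,E^{K'}_\eta:h_\theta(\eta)>h_\theta(\xi)\rangle$.
* **(R3)** If $\theta\in K$ is generic and $\theta+\pi\in K'$, then $\mathrm{Hom}^\bullet(E^{K'}_\eta,E^K_\xi)$ is one-dimensional for $\eta=\xi$. It vanishes if $\eta\ne\xi$ and $h_\theta(\xi)\ge h_\theta(\eta)$.

The objects $E^K_\xi$ need not be exceptional. For $\theta\in K$ put
$$\mathcal H_\theta^{>c}=\langle E^K_\xi:h_\theta(\xi)>c\rangle,$$
and define $\mathcal H_\theta^{\ge c}$ likewise. By (R2) and descending induction on $c$, these categories do not depend on the choice of $K\ni\theta$.

**Theorem 2.1.** *Given a rotating system, there is a semiorthogonal decomposition $D=\langle\mathcal R,\mathcal B,\dots,\mathcal B(m-1)\rangle$ such that:*

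* *$\mathcal B$ is generated by an exceptional collection of length $|\Xi\setminus u^{-1}(0)|/m$;*
* *$\mathcal R$ is generated by completely orthogonal exceptional objects $T_\xi$, $\xi\in u^{-1}(0)$;*
* *$\tau(T_\xi)$ is a shift of $T_{g\xi}$.*

*If $\mathrm{Aut}(X)$ preserves $\mathcal H^{>c}_\theta$ for all $c$ and all generic $\theta$, then it permutes the objects of each collection.*

*Proof.* **Step 1: convexity.** The category generated by all $E^K_\xi$, for a fixed $K$, is independent of $K$. By (R1) it contains all twists of a line bundle, so it equals $D$. For $0\ne F\in D_{\rm qc}(X)$ and $\theta\in K$ we may therefore define
$$\varphi_F(\theta)=\max\{h_\theta(\xi):\mathrm{Hom}^\bullet(E^K_\xi,F)\neq0\}.$$
This is the least $c$ with $\mathrm{Hom}(\mathcal H_\theta^{>c},F)=0$, so it does not depend on $K$.

At a common endpoint of two chambers, (R2) shows that the set of $\xi$ attaining the maximum is the same for both chambers. Hence $\varphi=\varphi_F$ is, near every point, a maximum of finitely many sinusoids $\theta\mapsto h_\theta(\xi)$. It is thus continuous and piecewise sinusoidal, and its derivative has jumps $j_r\ge0$ at a locally finite set of points $r$.

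Integrating $\varphi''+\varphi=\sum j_r\delta_r$ by parts gives
$$\varphi(\theta)+\varphi(\theta+\pi)=\sum_{\theta<r<\theta+\pi}j_r\sin(r-\theta)\ \ge0. \tag{1}$$
Similarly, for $t_1<t<t_2<t_1+\pi$,
$$\sin(t_2-t_1)\,\varphi(t)\le\sin(t_2-t)\,\varphi(t_1)+\sin(t-t_1)\,\varphi(t_2). \tag{2}$$
Indeed, the right side minus the left side is
$$\sum_{t_1<r<t_2}j_r\sin(\min(r,t)-t_1)\sin(t_2-\max(r,t)).$$

**Step 2: opposite half-planes.** We claim that for all $\theta$ and $c$ there are semiorthogonal decompositions
$$D=\langle\mathcal H_\theta^{>c},\mathcal H_{\theta+\pi}^{\ge-c}\rangle=\langle\mathcal H_\theta^{\ge c},\mathcal H_{\theta+\pi}^{>-c}\rangle. \tag{3}$$
The second follows from the first by slightly decreasing $c$. Semiorthogonality follows from (R3), after perturbing $\theta$ if necessary.

A nonzero $F\in D_{\rm qc}(X)$ right orthogonal to both factors would satisfy $\varphi_F(\theta)\le c$ and $\varphi_F(\theta+\pi)<-c$. This contradicts (1). So the two factors generate $D$ as a thick subcategory, by the Ravenel–Neeman theorem [BvdB, Theorem 2.1.2]. Extensions between two semiorthogonal thick subcategories of $D$ are already closed under summands [IY, Proposition 2.1]. This proves (3).

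In particular all the categories $\mathcal H$ are admissible, and for $0\neq F\in D$,
$$F\in\mathcal H_\theta^{>c}\iff\varphi_F(\theta+\pi)<-c,\qquad F\in\mathcal H_\theta^{\ge c}\iff\varphi_F(\theta+\pi)\le-c. \tag{4}$$

**Step 3: graded pieces.** Let $\theta\in K$ be generic and let $\theta+\pi\in K'$. Fix $z\in u(\Xi)\cup\{0\}$, and put $c_t=\mathrm{Re}(e^{-it}z)$ and $c=c_\theta$. By (3),
$$D=\langle\mathcal H_\theta^{>c},\ \mathcal G_\theta(z),\ \mathcal H_{\theta+\pi}^{>-c}\rangle,\qquad\mathcal G_\theta(z)=\mathcal H_\theta^{\ge c}\cap\mathcal H_{\theta+\pi}^{\ge-c}.$$
Let $\mathcal N$ be the admissible subcategory generated by the two outer factors, so that $\mathcal G_\theta(z)\simeq D/\mathcal N$.

If $0\ne F\in\mathcal N^\perp$, then $\varphi_F(\theta)\le c$ and $\varphi_F(\theta+\pi)\le-c$. By (1), both are equalities and $\varphi_F$ is a single sinusoid on $[\theta,\theta+\pi]$. By genericity this sinusoid is $c_t$. Since $\mathcal N={}^\perp(\mathcal N^\perp)$, we obtain
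$$\mathcal H_t^{>c_t}\subset\mathcal N\qquad(\theta\le t\le\theta+\pi). \tag{5}$$
Applying (R2) repeatedly, for $u(\xi)=z$ we get
$$E^{K''}_\xi\equiv E^K_\xi \bmod\mathcal N\quad\text{for every chamber $K''$ meeting }[\theta,\theta+\pi]. \tag{6}$$

For $u(\xi)=z$, let $T^\theta_\xi$ and $T'_\xi$ be the components in $\mathcal G_\theta(z)$ of $E^K_\xi\in\mathcal H^{\ge c}_\theta$ and $E^{K'}_\xi\in\mathcal H^{\ge-c}_{\theta+\pi}$. The $T_\xi^\theta$ generate $\mathcal G_\theta(z)$. Semiorthogonality gives
$$\mathrm{Hom}^\bullet(T'_\eta,T^\theta_\xi)=\mathrm{Hom}^\bullet(E^{K'}_\eta,E^K_\xi).$$
By (6), $T'_\eta$ is a shift of $T^\theta_\eta$. So (R3) shows that the $T^\theta_\xi$ with $u(\xi)=z$ are exceptional and completely orthogonal.

Shift each of them so that its top cohomology sheaf lies in degree $0$. An automorphism of $X$ preserving all $\mathcal H_\theta^{>c}$ preserves $\mathcal G_\theta(z)$, and therefore permutes these objects.

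**Step 4: rays.** Put $\mathcal P_t=\mathcal H_t^{>0}$. For $r\in\mathbb R$ and small $\varepsilon>0$, Step 3 gives a semiorthogonal decomposition
$$\mathcal P_{r+\varepsilon}=\langle\mathcal P_r,\mathcal C_r\rangle .$$
Here $\mathcal C_r$ is generated by the exceptional collection of those $T^{r+\varepsilon}_\xi$ with $u(\xi)\in\mathbb R_{>0}\,ie^{ir}$. By (R1), $\mathcal C_{r+2\pi/m}=\mathcal C_r(1)$.

We have $\mathcal C_r\subset\mathcal P_{r+\varepsilon}$ and $\mathcal C_r\subset{}^\perp\mathcal P_r=\mathcal H^{\ge0}_{r+\pi}$. Hence (2) and (4) imply
$$\mathcal C_r\subset\mathcal P_t\qquad(r<t<r+\pi). \tag{7}$$

Suppose that $h_t(\xi)\ne0$ whenever $u(\xi)\neq0$. We claim that there is a semiorthogonal decomposition, ordered by increasing $r$,
$$\mathcal P_t=\langle\mathcal C_r:t-\pi<r<t\rangle. \tag{8}$$
To see this, put $\mathcal Q_r=\mathcal P_r\cap\mathcal P_t$. It is zero for $r$ near $t-\pi$, by (3), and it equals $\mathcal P_t$ for $r$ near $t$.

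Let $t-\pi<r<t$. We have $\mathcal P_r\subset\mathcal P_{r-\varepsilon}$, while (2) and (4) give $\mathcal P_{r-\varepsilon}\cap\mathcal P_t\subset\mathcal P_r$. Thus $\mathcal Q_{r-\varepsilon}=\mathcal Q_r$. By (7), $\mathcal Q_{r+\varepsilon}=\langle\mathcal Q_r,\mathcal C_r\rangle$. This proves (8).

**Step 5: conclusion.** Fix a generic $\theta\in K$ and set
$$\mathcal R=\mathcal G_\theta(0),\qquad T_\xi=T_\xi^\theta,\qquad\mathcal B=\langle\mathcal C_r:\theta<r<\theta+2\pi/m\rangle .$$
By Serre duality and (8),
$$D=\langle\mathcal P_\theta,\mathcal R,\mathcal P_{\theta+\pi}\rangle=\langle\mathcal R,\mathcal P_{\theta+\pi},\mathcal P_{\theta+2\pi}\rangle=\langle\mathcal R,\mathcal B,\dots,\mathcal B(m-1)\rangle .$$
Take $\mathcal N$ as in Step 3 with $z=0$. It contains $\mathcal B\subset\mathcal P_{\theta+\pi}$, and by (5) it contains $\mathcal P_\theta(1)=\mathcal P_{\theta+2\pi/m}$. Using (6), for $u(\xi)=0$ we find
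$$\tau(T_\xi)\equiv T_\xi(1)\equiv E_{g\xi}^{K+2\pi/m}\equiv E^K_{g\xi}\equiv T_{g\xi}\quad\bmod\mathcal N .$$
Both ends lie in $\mathcal R\simeq D/\mathcal N$, so they are isomorphic up to shift. ∎

## 3. Theorem A for Grassmannians

Let $X=\mathrm{Gr}(k,V)$ with $\dim V=n$, so $m=n$. Let $p:\mathrm{Fl}(U)\to X$ be the full flag bundle, and put $L_i=(U_i/U_{i-1})^\vee$. For $a\in\mathbb Z^k$ define
$$E(a)=Rp_*\bigotimes_iL_i^{a_i-k+i}.$$
This is Hsu's monomial $\mathsf F_{s_k}\cdots\mathsf F_{s_1}(\mathbb C)$ with $s_i=k-i-a_i$.

By Bott's theorem, $E(a)=0$ if two entries coincide, and permuting the entries only shifts $E(a)$. For a set $A=\{a_1>\dots>a_k\}$ we get the bundle $E_A=\Sigma^\lambda U^\vee$ with $\lambda_i=a_i-k+i$.

The Koszul complex of $U_1\subset V\otimes\mathcal O$ is exact. Twisting it and pushing it forward gives the staircase relation (compare [F1]):
$$E(a_1+n,a_2,\dots)\equiv E(a_1,a_2,\dots)\quad\bmod\ \langle E(a_1+j,a_2,\dots):0<j<n\rangle. \tag{9}$$

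Let $\Xi$ be the set of $k$-subsets of $\mathbb Z/n$. For $I\in\Xi$ and $s\in\mathbb Z$, let $I_s$ be the lift of $I$ to $[s,s+n)$, and put $E_{I,s}=E_{I_s}$. For fixed $s$ these bundles form Kapranov's full exceptional collection [Kap], twisted by $\mathcal O(s)$.

**Lemma 3.1.** *Let $s<s'<s+n$. Let $\delta:\mathbb Z/n\to\mathbb R$ be strictly increasing on $[s,s')$ and strictly decreasing on $[s',s+n)$, and put $\delta(I)=\sum_{a\in I}\delta(a)$. Then $\mathrm{Hom}^\bullet(E_{I,s'},E_{J,s})$ is one-dimensional for $I=J$. It vanishes if $I\ne J$ and $\delta(J)\ge\delta(I)$.*

*Proof.* For any $A$ and $B$, the bundle $E_A^\vee\otimes E_B$ is a direct sum of bundles $E_C$. By Bott's theorem, $H^\bullet(E_C)=0$ if $C$ meets $[k-n,-1]$. Otherwise $H^\bullet(E_C)$ is an irreducible $\mathrm{GL}(V)$-module in a single degree, with $\rho$-shifted highest weight $C\cup[k-n,-1]$. This module determines $C$, and hence the degree. So no cancellation occurs in the equivariant Euler characteristic $\chi(E_A,E_B)$.

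Let $x_1,\dots,x_n$ be the torus weights of $V^\vee$. Localization, Weyl's character formula and the Cauchy–Binet formula give
$$\chi(E_A,E_B)=\sum_{|S|=k}\frac{\det(x_i^{-a})_{i\in S,a\in A}\ \det(x_i^{b})_{i\in S,b\in B}}{\prod_{i\in S}\prod_{j\ne i}(1-x_j/x_i)}=\det\big(\chi(\mathbb P(V),\mathcal O(b-a))\big)_{a\in A,\,b\in B}.$$
The entries with $-n<b-a<0$ vanish.

Take $A=I_{s'}$ and $B=J_s$, and let $f:A\to B$ be a bijection giving a nonzero term of the determinant. If $a<s+n$, then $s'\le a\le f(a)<s+n$. If $a\ge s+n$, then $s\le f(a)\le a-n<s'$. In both cases $\delta(f(a))\le\delta(a)$, with equality only when $f(a)\equiv a\pmod n$.

So if $\delta(J)\ge\delta(I)$, a nonzero term exists only for $I=J$. In that case there is exactly one, and it is plus or minus a monomial. ∎

### The rotating system

Put $gI=I+1$ and $u(I)=\sum_{a\in I}e^{2\pi ia/n}$. The quantum spectrum is reduced. Its points are the $k$-sets of roots of $x^n=(-1)^{k-1}$, and $c_1$ is $n$ times their sum [R]. So $\mathrm{QS}\cong\Xi$ equivariantly, with $c_1$ a nonzero multiple of $u$.

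Write $\theta=2\pi t/n$ and $h(a)=\cos(2\pi(a-t)/n)$, so that $h_\theta(I)=\sum_{a\in I}h(a)$. Let $K_s$ be the chamber $s-1+n/2\le t\le s+n/2$, and put $E^{K_s}_I=E_{I,s}$. Property (R1) is clear.

For (R2), the chambers $K_s$ and $K_{s+1}$ meet at $t=s+n/2$. There $h(a)>h(s)=h(s+n)$ for $s<a<s+n$. If $s\notin I$, the two lifts of $I$ agree. Otherwise we apply (9) with $a_1=s$.

For (R3), let $\theta\in K_s$ be generic. Then $\theta+\pi\in K_{s'}$ with $s'=\lceil t\rceil$, and Lemma 3.1 applies with $\delta=h$.

### Automorphisms

The bundles $E_A$ are homogeneous, and $\mathrm{Aut}(X)$ is connected unless $n=2k\ge4$ [Dem]. In that case we must also consider a duality $\sigma$, for which $\sigma^*U^\vee\cong Q=V/U$.

After twisting, assume $-1<t<0$. The relevant interval is then $[-k,k)$. If $A\subset[-k,k)$ has $l$ nonnegative elements, then
$$E_A=\Sigma^{\alpha;\beta}U^\vee(l-k),\qquad\alpha\subset l\times(k-l),\quad\beta\subset(k-l)\times l,$$
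where $(\alpha;\beta)=(\alpha_1,\dots,\alpha_l,-\beta_{k-l},\dots,-\beta_1)$.

Adding a box of content $x$ to $\alpha$ lowers the height by $e(x)=h(l-1+x)-h(l+x)>0$. Since $h(a-k)=-h(a)$, adding a box of content $x$ to $\beta$ lowers the height by $e(-x)$. Thus $(\beta^T;\alpha^T)$ has the same height as $(\alpha;\beta)$, and passing to subdiagrams raises the height.

By the Littlewood–Richardson rule, $\Sigma^\alpha U^\vee\otimes\Sigma^\beta U$ contains $\Sigma^{\alpha;\beta}U^\vee$, and all its summands are of the form $\Sigma^{\alpha';\beta'}U^\vee$ with $\alpha'\subset\alpha$ and $\beta'\subset\beta$. So $\sigma^*E_A$ is a summand of $\Sigma^\alpha Q\otimes\Sigma^\beta Q^\vee(l-k)$. By (S) and the same rule, this bundle lies in
$$\langle\Sigma^{\beta';\alpha'}U^\vee(l-k):\beta'\subset\beta^T,\ \alpha'\subset\alpha^T\rangle .$$
Hence $\sigma$ preserves each $\mathcal H_\theta^{>c}$. Theorem 2.1 now proves Theorem A for $\mathrm{Gr}(k,n)$. ∎

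## 4. Theorem A for Lagrangian Grassmannians and spinor varieties

In both cases there is an exact sequence $0\to U\to V\otimes\mathcal O\to U^\vee\to0$ with $U$ of rank $n$. Write $L^c=(\det U^\vee)^{c/2}$, and use the following notation.

| $X$ | $M$ | allowed $c$ | $\mathcal O(1)$ | $m$ |
|---|---|---|---|---|
| $\mathrm{LGr}(n,2n)$ | $n+1$ | even integers | $L^2$ | $M$ |
| $\mathrm{OGr}_+(n,2n)$ | $n-1$ | all integers | $L$ | $2M$ |

In both cases $\omega_X=L^{-2M}$.

### The objects

Let $A\subset\mathbb Z$ contain all very negative integers and no very positive ones. It can be written uniquely as $\{\lambda_i-i+c:i\ge1\}$, where $\lambda$ is a partition and the integer $c$ is called the *charge*. When $c$ is allowed, put $E_A=\Sigma^\lambda U^\vee\otimes L^c$.

Call $I\subset\mathbb Z$ *antiperiodic* if $a\in I\iff a+M\notin I$. For such $I$ put
$$I_s=(-\infty,s)\cup\big(I\cap[s,s+M)\big).$$
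If $p=|I\cap[s,s+M)|$, then $I_s$ has charge $s+p$ and its diagram lies in the $p\times(M-p)$ box. Every diagram in this box occurs.

If $s\in I$, then $I_{s+1}=I_s$. Otherwise $I_{s+1}=I_s\cup\{s,s+M\}$. So the parity of the charge depends only on $I$.

In the spinor case, let $\Xi$ consist of all antiperiodic sets, with $gI=I+1$. In the Lagrangian case, let $\Xi$ consist of those of even charge, with $gI=I+2$. With $\zeta=e^{\pi i/M}$, put
$$u(I)=\sum_{a\in I\bmod 2M}\zeta^a=\sum_{s\le a<s+M}\pm\zeta^a,$$
where the sign is $+$ exactly when $a\in I$.

Write $\theta=\pi t/M$. Let $K_s$ be the chamber $s-1\le t\le s$, and put $E_I^{K_s}=E_{I_s}$. Property (R1) is clear. For $\theta\in K_s$ the function $\cos(\pi(a-t)/M)$ strictly decreases on the integers of $[s,s+M)$. Therefore:

$(*)$ *If $\theta\in K_s$, and $I_s$ and $J_s$ have the same charge, and the diagram of $J_s$ is properly contained in that of $I_s$, then $h_\theta(J)>h_\theta(I)$.*

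### The quantum spectrum

Let $\sigma_i$ denote the special Schubert classes. The presentations of Kresch and Tamvakis [KT1, KT2], at quantum parameter $1$, can be written as follows:
$$\begin{aligned}\mathrm{LGr}:&\quad f(x)f(-x)=1+\tfrac14(-1)^Mx^{2M},&&f=1+\textstyle\sum_{i=1}^{n}\sigma_ix^i+\tfrac12x^{M};\\ \mathrm{OGr}_+:&\quad f(x)f(-x)=1+4(-1)^Mx^{2M},&&f=1+2\textstyle\sum_{i=1}^{M}\sigma_ix^i.\end{aligned}$$
The solutions have the form $f=\prod_{a\in I\bmod2M}(1+\gamma\zeta^ax)$, with $I$ antiperiodic and $\gamma\ne0$ a fixed constant.

In the Lagrangian case the prescribed leading coefficient selects one parity of $I$. We may take it to be even, replacing $\gamma$ by $\gamma\zeta$ if necessary.

In both cases the number of solutions equals $\dim H^\bullet(X)$. So the spectrum is reduced and is equivariantly identified with $\Xi$, with $c_1$ a nonzero multiple of $u$.

### Verification of (R2)

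**Lemma 4.1.** *Let $p+q=M-1$ and $\kappa\subset p\times q$. Let $\mathcal N$ be generated by*

* *$\Sigma^\nu U^\vee$ for $\nu\subsetneq\kappa+1^p$;*
* *$\Sigma^\nu U^\vee\otimes L^2$ for $\nu\subsetneq(q,\kappa)$;*
* *in the spinor case, also $\Sigma^\nu U^\vee\otimes L$ for $\nu\subset\kappa$.*

*Then $\Sigma^{\kappa+1^p}U^\vee\equiv\Sigma^{(q,\kappa)}U^\vee\otimes L^2\bmod\mathcal N$.*

*Proof.* For $\alpha\subset\kappa$ and $0\le a\le n$ put
$$Z(a,\alpha)=\Lambda^aU^\vee\otimes\Sigma^\alpha U^\vee,\qquad\mathcal Z_\alpha=\langle Z(a',\beta):0\le a'\le n,\ \beta\subsetneq\alpha\rangle .$$
Let $\Sigma^\nu U^\vee$ be a summand of $Z(a,\alpha)$, and let $\bar\nu$ be $\nu$ with its first column removed. By Pieri's rule, $\bar\nu\subset\alpha$ and $\Sigma^\nu U^\vee$ is a summand of $Z(\nu_1^T,\bar\nu)$. Hence
$$Z(a,\alpha)\equiv\Sigma^{\alpha+1^a}U^\vee\quad\bmod\mathcal Z_\alpha, \tag{10}$$
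where the right side means $0$ if $\alpha$ has more than $a$ rows.

Put $b=n-a$, so that $\Lambda^aU^\vee=\Lambda^bU\otimes L^2$. By (S), $\mathcal Z_\alpha$ is also generated by the bundles $\Lambda^{b'}U\otimes\Sigma^{\beta^T}U\otimes L^2$ with $\beta\subsetneq\alpha$. Modulo this category, $Z(a,\alpha)\equiv\Lambda^bU\otimes\Sigma^{\alpha^T}U\otimes L^2$. The same Pieri argument gives
$$Z(a,\alpha)\equiv\Sigma^{\alpha^T+1^b}U\otimes L^2\quad\bmod\mathcal Z_\alpha, \tag{11}$$
where the right side means $0$ if $\alpha_1>b$. If $\alpha_1\le b$, then by (S) the right side is congruent to $\Sigma^{(b,\alpha)}U^\vee\otimes L^2$ modulo the bundles $\Sigma^\nu U^\vee\otimes L^2$ with $\nu\subsetneq(b,\alpha)$.

We show by induction on $\alpha$ that $Z(a,\alpha)\in\mathcal N$, except possibly for $Z(p,\kappa)$ and $Z(n-q,\kappa)$. The induction hypothesis gives $\mathcal Z_\alpha\subset\mathcal N$. Then (10) handles $a\le p$, and (11) handles $a\ge n-q$. These formulas also identify the two exceptions, modulo $\mathcal N$, with the two bundles in the lemma.

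In the Lagrangian case $n-q=p$. So the induction is complete, the two exceptions coincide, and the lemma follows.

In the spinor case $n-q=p+2$. Let $\mathbb S^\pm$ be the half-spin representations. The bundles $\mathbb S^\pm\otimes L$ have filtrations with factors $\Lambda^aU^\vee$, where $a$ runs over one parity class for each sign. Tensoring with $\Sigma^\alpha U^\vee$ gives two objects of $\mathcal N$ filtered by the $Z(a,\alpha)$.

The parity class of $p+1$ gives $Z(p+1,\alpha)\in\mathcal N$, which completes the induction. The other class, for $\alpha=\kappa$, gives $Z(p,\kappa)\equiv Z(p+2,\kappa)\bmod\mathcal N$. ∎

Now consider the common endpoint $t=s$ of $K_s$ and $K_{s+1}$. We may assume $s\notin I$. Let $p=|I\cap(s,s+M)|$, $q=M-1-p$ and $c=s+p$.

Let $\kappa\subset p\times q$ be the diagram of $I_s\cup\{s\}$, which has charge $c+1$. Then $I_s$ has diagram $\kappa+1^p$ and charge $c$, while $I_{s+1}$ has diagram $(q,\kappa)$ and charge $c+2$.

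Apply Lemma 4.1, twisted by $L^c$. By $(*)$, the generators of the first two kinds have greater height than $I$. In the spinor case, $I_s\cup\{s\}=J_s$ for some $J\in\Xi$ with $h_\theta(J)=h_\theta(I)+2$. So by $(*)$ the generators of the third kind also have greater height. This proves (R2).

### Verification of (R3)

**Lemma 4.2.** *Let $0<d<2M$, with $d$ even in the Lagrangian case. Put $q=\lceil d/2\rceil$ and $r=M-\lfloor d/2\rfloor$. If $\nu$ is a partition with $H^\bullet(\Sigma^\nu U^\vee\otimes L^{-d})\ne0$, then $\nu_r\ge q$. For even $d$ and $\nu=(q^r)$ the cohomology is one-dimensional.*

*Proof.* Put $x_i=\nu_i+n-i\ge0$ for $1\le i\le n$, and apply Bott's theorem.

In the Lagrangian case the $\rho$-shifted weight is $(x_i+1-d/2)_i$. It is regular only if $x_i+x_j\ne d-2$ for all $i\le j$. So at most $d/2-1$ of the $x_i$ lie in $[0,d-2]$, and hence $x_r\ge d-1$.

In the spinor case the shifted weight is $(x_i-d/2)_i$. It is regular only if $x_i+x_j\ne d$ for all $i<j$. So at most $\lfloor d/2\rfloor+1$ of the $x_i$ lie in $[0,d]$, and hence $x_r\ge d+1$.

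Both inequalities say that $\nu_r\ge q$. For even $d$ and $\nu=(q^r)$ the shifted weights are, respectively,
$$(n,\dots,q,-1,\dots,1-q)\qquad\text{and}\qquad(n-1,\dots,q+1,0,-1,\dots,-q).$$
Each is Weyl conjugate to $\rho$. ∎

Let $\theta\in K_s$ be generic, so that $\theta+\pi\in K_{s+M}$. Suppose $I_s$ has charge $s+p$ and diagram $\lambda$, and $J_s$ has charge $s+p'$ and diagram $\mu$.

By antiperiodicity, $J_{s+M}$ has charge $s+2M-p'$. Its diagram is the transpose of the complement $\mu^c$, where $\mu^c_i=M-p'-\mu_{p'+1-i}$ for $i\le p'$. Put $d=2M-p-p'$. By (S), $\mathrm{Hom}^\bullet(E_{J_{s+M}},E_{I_s})$ is built by extensions from shifted copies of
$$H^\bullet(\Sigma^\alpha U^\vee\otimes\Sigma^\lambda U^\vee\otimes L^{-d}),\qquad\alpha\subset\mu^c,$$
with $\alpha=\mu^c$ occurring once.

If $d=0$ or $d=2M$, then $I=J$ and the Hom space is $H^\bullet(\mathcal O)$ or $H^\bullet(\omega_X)$, as required. Otherwise apply Lemma 4.2, where now
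$$r=\lceil(p+p')/2\rceil,\qquad q=M-\lfloor(p+p')/2\rfloor .$$
Every summand $\Sigma^\nu U^\vee$ of $\Sigma^\alpha U^\vee\otimes\Sigma^\lambda U^\vee$ satisfies Weyl's inequalities $\nu_r\le\lambda_i+\alpha_{r+1-i}$ for $1\le i\le r$. There are three cases.

* If $p<p'$, then $r>p$ and $\nu_r\le\alpha_1\le M-p'<q$. The Hom space vanishes.
* If $p>p'$, then $r>p'$ and $\nu_r\le\lambda_1\le M-p<q$. The Hom space vanishes.
* If $p=p'$, nonvanishing requires $q\le\lambda_i+q-\mu_i$ for all $i\le p$. So $\mu\subset\lambda$, and by $(*)$ either $I=J$ or $h_\theta(I)<h_\theta(J)$.

Finally, let $I=J$. Then $|\nu|=|\alpha|+|\lambda|\le pq$. So only $\alpha=\mu^c$ and $\nu=(q^p)$ contribute, with multiplicity one, and the Hom space is one-dimensional. This proves (R3).

For the varieties in question $\mathrm{Aut}(X)$ is the connected adjoint group [Dem], and all our bundles are homogeneous. Theorem 2.1 completes the proof of Theorem A. ∎

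## 5. Proof of Theorem B

We return to the notation of §3. Write $E_{I,s}=\Sigma^{\lambda(I,s)}U^\vee(s)$. As $s$ varies, $\lambda(I,s)$ runs through one cyclic orbit of diagrams. The length of this orbit is the period $o(I)$ of $I$.

Define the *cost*
$$C(I,s)=\sum_{a\in I_s}\psi(a-s),\qquad\psi(x)=x+2^{x-n}.$$
Call $s$ *optimal* for $I$ if it minimizes $C(I,\cdot)$.

The integer part of $C(I,s)$ is $|\lambda(I,s)|+\binom k2$. It drops by $k$ when $s\notin I$ is replaced by $s+1$, so its minimum is attained only at elements of $I$. Write $I_s-s=\{b_0<\dots<b_{k-1}\}$. Replacing $s$ by $s+b_j$ changes the integer part by $jn-kb_j$. So the integer part is least exactly when $b_j\le jn/k$ for all $j$, that is, when $\lambda(I,s)$ is upper triangular.

The fractional part of $C(I,s)$ orders diagrams lexicographically. Hence $s$ is optimal exactly when $\lambda(I,s)$ is minimal. The optimal values form one residue class modulo $o(I)$. Fonarev's collection consists of the bundles $E_{I,s}$ with $s$ the least nonnegative optimal value for $I$.

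### (1) Fullness

For $w\ge0$, a *$w$-selection* is a function $s:\Xi\to\{0,\dots,n-1\}$ such that each $s(I)$ minimizes $C(I,s)+ws$ over this range. Order the bundles $E_{I,s(I)}$ first by $s(I)$ and then by the size of the diagram.

*Every selection gives an exceptional collection.* For equal values of $s$ this is Kapranov's theorem. Suppose $s=s(J)<s'=s(I)$, and put
$$\delta(a)=\psi\big((a-s')\bmod n\big)-\psi\big((a-s)\bmod n\big).$$
Since $\psi$ is strictly convex, $\delta$ strictly increases on $[s,s')$ and strictly decreases on $[s',s+n)$. Moreover
$$\delta(I)=C(I,s')-C(I,s)\le w(s-s')\le C(J,s')-C(J,s)=\delta(J).$$
Lemma 3.1 gives $\mathrm{Hom}^\bullet(E_{I,s'},E_{J,s})=0$, as required.

*Exchanging one object preserves fullness.* Suppose two exceptional collections of equal length share all but one object, and the first is full. The quotient of $D$ by the shared objects is equivalent to $D^b(\mathrm{pt})$. The remaining object of the second collection has nonzero image there, because the classes of an exceptional collection are independent in $K_0$. So the second collection is also full.

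Two $w$-selections are connected by changing one value at a time. Hence, for a given $w$, either all selections are full or none is. For $w'$ close to $w$, every $w'$-selection is a $w$-selection. So fullness is a locally constant property of $w\in[0,\infty)$.

For $w\gg0$ the only selection is $s=0$, which is Kapranov's full collection. Therefore every $0$-selection is full, including Fonarev's. ∎

### (2) The residual category

The computation above with $w=0$ shows that, for $s'$ optimal for $I$ and $s$ optimal for $J$,
$$\mathrm{Hom}^\bullet(E_{I,s'},E_{J,s})=0\qquad\text{if } I\ne J\text{ and } 0<s'-s<n. \tag{12}$$
Put $\mathcal B=\mathcal A_{n-1}$. By (12),
$$\mathrm{Hom}(\mathcal A_0(j),\mathcal B)=\mathrm{Hom}(\mathcal B(j),\mathcal A_0)=0\qquad(0<j<n).$$
Let $\mathcal R$ be the residual category of $\mathcal B$, and let $\mathrm{pr}:D\to\mathcal R$ be left adjoint to the inclusion. For $F,F'\in\mathcal A_0$ these vanishings give
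$$\mathrm{pr}(F(s))=\mathbb L_{\langle\mathcal B,\dots,\mathcal B(s)\rangle}F(s)=\tau^s\,\mathrm{pr}F\qquad(0\le s<n),$$
$$\mathrm{Hom}^\bullet(\tau^s\,\mathrm{pr}F',\mathrm{pr}F)=\mathrm{Hom}^\bullet(F'(s),F)\qquad(0<s<n). \tag{13}$$

Call $I$ *short* if $o(I)<n$, and put $R_{I,s}=\mathrm{pr}\,E_{I,s}$. In any $0$-selection, mutate the short members to the left past all the other members. This shows that the $R_{I,s(I)}$ with $I$ short form a full exceptional collection in $\mathcal R$, in the induced order.

Fix a proper divisor $o$ of $n$. Let $J_1,\dots,J_l$ be the sets of period $o$ for which $0$ is optimal, ordered by the size of their diagrams.

Every other short $J$ has an optimal value in the open interval $(o,n)$. Indeed, this interval contains at least $o(J)$ integers unless $o=o(J)=n/2$. In that case the optimal class of $J$ is nonzero modulo $n/2$, so it still meets the interval. Fix such a value for each of these $J$.

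Complete this choice to a $0$-selection in two ways: give all the $J_i$ the value $0$, or give them all the value $o$. In both cases the $J_i$ precede the other short members. Hence the exceptional collections
$$P_i=R_{J_i,0}\qquad\text{and}\qquad P_i'=R_{J_i,o}=\tau^oP_i$$
generate the same subcategory.

By (12) and (13), $\mathrm{Hom}^\bullet(P_i',P_j)=0$ for $i\ne j$. It follows that $P_i\in\langle P_1',\dots,P_i'\rangle$, and then that $\mathrm{Hom}^\bullet(P_i,P_j)=0$ for $i<j$. So the $P_i$ are completely orthogonal. The exceptional object $P'_i$ is therefore a shift of some $P_j$, and necessarily $j=i$.

Thus $\tau^{o(I)}$ fixes $R_{I,s(I)}=\tau^{s(I)}R_{I-s(I),0}$ up to shift, for every short $I$. The same then holds for $\tau^n$, and so for the Serre functor of $\mathcal R$. Serre duality now turns the one-sided orthogonality of the $R_{I,s(I)}$ into complete orthogonality. ∎

### (3) Minimality

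Let $D=\langle\mathcal A_0',\mathcal A_1'(1),\dots\rangle$ be a Lefschetz decomposition with $\mathcal A_0\supset\mathcal A_0'\supset\mathcal A_1'\supset\cdots$. By Serre duality, $\mathcal A'_i=0$ for $i\ge n$.

Let $F\in\mathcal A_i'$ with $i<n$. By part (2), $\mathrm{pr}F$ is a direct sum of shifts of objects $R_{I,0}$, with $I$ short and $0$ optimal for $I$.

Suppose one of these summands has $o=o(I)\le i$. Since $\tau^o$ fixes that summand up to shift, (13) gives $\mathrm{Hom}^\bullet(F(o),F)\ne0$. This is impossible, because $F(o)\in\mathcal A'_o(o)$ and $F\in\mathcal A'_0$.

So only sets with $o(I)>i$ occur. For these, $R_{I,0}\in\langle E_{I,0},\mathcal B\rangle\subset\mathcal A_i$. Hence $F\in\langle\mathrm{pr}F,\mathcal B\rangle\subset\mathcal A_i$.

We have shown that $\mathcal A'_i\subset\mathcal A_i$ for all $i$. Both families give semiorthogonal decompositions of $D$, so they coincide. ∎
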